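# Exceptional projections of Ahlfors regular sets: Orponen's question and the threshold 3/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orponen asked whether the exceptional set in Marstrand's projection theorem has Hausdorff dimension zero for every Ahlfors regular planar set. We show that the answer is no: for an Ahlfors 1-regular set it can have dimension 1. We also find the sharp substitute. The projections of every Ahlfors 1-regular set have Hausdorff dimension at least 3/4 outside a zero-dimensional set of directions, and 3/4 cannot be increased. The previous bound was 1/2.

## 1. Introduction

Write $\pi_\theta(x,y)=x+\theta y$, and let $\dim$ denote Hausdorff dimension. For $K\subset\mathbb R^2$ put
$$E(K,u)=\{\theta\in\mathbb R:\dim\pi_\theta K<u\}.$$
A closed set $K$ is *Ahlfors $s$-regular* if it is the support of a measure $\mu$ with $C^{-1}r^s\le\mu(B(z,r))\le Cr^s$ for all $z\in K$ and $0<r\le\operatorname{diam}K$.

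For a Borel set $K$ of dimension $s$, Marstrand [M] proved that $E(K,\min\{s,1\})$ is Lebesgue null. It can have dimension 1 [KM], but it has dimension 0 for self-similar sets without rotations [H]. Orponen asked whether regularity alone suffices.

**Question** ([O2, Question 1], restated in [O3]). If $K\subset\mathbb R^2$ is Ahlfors $s$-regular, is $\dim E(K,\min\{s,1\})=0$?

### Previous results

* Bourgain [B] proved $\dim E(K,s/2)=0$. Ren and Wang [RW] proved $\dim E(K,u)\le\max\{2u-s,0\}$ for $u\le\min\{s,1\}$. These bounds hold for all Borel sets of dimension $s$. We know of no better bound for general Ahlfors regular sets.
* For products of an $\alpha$-regular and a $\beta$-regular subset of $\mathbb R$, Orponen [O2] replaced $s/2$ by $\alpha+\beta\frac{1-\alpha}{2-\alpha}$. This is $2/3$ when $\alpha=\beta=1/2$.
* The answer is yes if the projections are measured by upper box dimension (Orponen [O3]). For packing dimension there are only countably many exceptions (Wu [W]).
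* Cohen, Shmerkin, Wang and Zakharov [CSWZ], building on work of Orponen and Shmerkin, showed that the exceptional set of any Borel set is null for every uniformly perfect measure.
* In the negative direction, the exceptional set of a 1-regular set can contain a dense $G_\delta$ set [O1]. Orponen and Ren [OR] gave examples at a single scale $\delta$, in which the measure on directions has Frostman constant a power of $\log(1/\delta)$. Neither result gives an exceptional set of positive Hausdorff dimension.

### New results

**Theorem A.** There is a compact Ahlfors 1-regular set $K\subset\mathbb R^2$ such that
$$\dim E(K,1)=1,\qquad\text{and}\qquad \dim E(K,u)>0\ \text{ for every }u>3/4.$$
The Question also has a negative answer for every $s\in(3/4,5/4)$.

**Theorem B.** Let $K\subset\mathbb R^2$ be Ahlfors $s$-regular, $0<s<2$. Put $t=\min\{s,2-s\}$ and
$$u_s=\min\{s,1\}-\frac{t^4}{(1+t)(1+t^2)}.$$
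Then $\dim E(K,u_s)=0$.

We have $u_s>s/2$ for all $s$, and $u_1=3/4$. So the two theorems meet:

> $\dim E(K,u)=0$ holds for all Ahlfors 1-regular $K\subset\mathbb R^2$ if and only if $u\le 3/4$.

We do not claim that $u_s$ is optimal for $s\ne1$.

Orponen [O3, Remark 1.7] also suggested that his theorem on upper box dimension might hold for all compact sets. A variant of our construction disproves this.

**Theorem C.** For every $\eta>0$ there is a compact $K\subset\mathbb R^2$ with $\dim K>1$ and $\dim\{\theta:\overline{\dim}_{\rm B}\,\pi_\theta K<1\}>1-\eta$.

### Method

Our starting point is the work of Fiedler and Stull [FS] on universal sets of directions. They cut the scales of a regular set into short windows, on each of which only a short initial segment of the direction matters. They apply this to directions whose binary expansions have blocks of zeros placed along a tower sequence.

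For Theorem A we use such directions for the opposite purpose. Inside each step of the tower we place the zeros periodically, as in the single-scale example of [OR]. One periodic pattern is destroyed by carries after exponentially many digits. Two superimposed patterns survive for doubly exponentially many digits. That leaves enough scales to treat every initial segment of the direction in turn.

For Theorem B we use the window principle twice, with windows of length about $\log\log n$ and $\log n$ at scale $2^{-n}$. For $s=1$ the two steps improve the exponent from $0$ to $1/2$ and then to $3/4$. Comparing two nearby directions through an inverse theorem is an idea from [O2, O3, W], and averaging entropy over windows goes back to [HS]. The obstacle noted in [O3] is that the failure probabilities must be summable over scales. We overcome it by coupling the two directions symmetrically and applying the chain rule.

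Logarithms are to base 2, and $\mathbb N=\{1,2,\dots\}$.

## 2. Proof of Theorem A

For $S\subset\mathbb N$ let $\Sigma(S)=\{\sum_{j\in S}\varepsilon_j2^{-j}:\varepsilon_j\in\{0,1\}\}$. It is standard that $\dim\Sigma(S)$ equals the lower density of $S$. Residues modulo $L$ are taken in $\{1,\dots,L\}$.

**Lemma 1.** Let $T\subset\mathbb N$, and suppose that $\{1,\dots,n\}\setminus T$ consists of $J$ intervals of integers. Then the set of sums of three elements of $\Sigma(\mathbb N\setminus T)$ can be covered by $O(3^J2^{\,n-|T\cap[1,n]|})$ intervals of length $2^{-n}$.

*Proof.* Up to an error $3\cdot2^{-n}$, each sum equals $\sum_I m_I2^{-\max I}$. Here $I$ runs over the $J$ intervals, and the $m_I$ are integers with $0\le m_I<3\cdot2^{|I|}$. ∎

### The directions

Put $M_0=2$, $M_i=M_{i-1}^2\,2^{M_{i-1}}$ and $c_i=\log M_i$. Then $c_i$ is an integer, $c_i>M_{i-1}$, and $c_i=(1+o(1))M_{i-1}$.

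A *parameter* is a pair $q=(\alpha,\lambda)$ of positive rationals with $\lambda>2\alpha+1$. Fix an enumeration of all parameters. Given $q$, put $a_i=\lceil\alpha c_i\rceil$ and $L_i=\lceil\lambda c_i\rceil$, and define
$$T_i=\{j\in\mathbb N: j\bmod L_i\in[1,a_i]\},\qquad R_i=\{p\in\mathbb N:p\bmod L_i\in[a_i+c_i,\,L_i-a_i]\},$$
$$S=\bigcup_{i\ge1}R_i\cap(M_{i-1},M_i],\qquad D_q=\Sigma(S).$$

Let $\rho=(\lambda-2\alpha-1)/\lambda$. The periodic set $R_i$ has density $\rho+o(1)$. Its first run starts at $a_i+c_i=(1+\alpha+o(1))M_{i-1}$, which exceeds $M_{i-1}$. Since $L_i=o(M_i)$, we get $|S\cap[1,M_i]|\ge(\rho-o(1))M_i$. Hence, for $M_{i-1}<r\le M_i$,
$$|S\cap[1,r]|\ge(\rho-o(1))\big(M_{i-1}+\max\{0,r-a_i-c_i\}\big)\ge(\rho-o(1))\frac r{1+\alpha}.$$
Therefore
$$\dim D_q\ge\frac{\lambda-2\alpha-1}{\lambda(1+\alpha)}.\tag{1}$$

### The set

For each $i\ge1$ consider the *blocks of generation $i$*,
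$$\big(M_i2^{(r-1)M_{i-1}},\,M_i2^{rM_{i-1}}\big],\qquad 1\le r\le M_{i-1}2^{M_{i-1}}.$$
They are disjoint and lie in $(M_i,M_{i+1}]$, because the last one ends at $M_i2^{M_i}$. Label them bijectively by the pairs $(q,\varphi)$, where $q$ is one of the first $M_{i-1}$ parameters and $\varphi\in2^{-M_{i-1}}\mathbb Z\cap[0,1)$.

Suppose that $j$ lies in the block of generation $i$ labelled $(q,\varphi)$, and that $j\in T_i\cap T_{i+1}$, where these sets are formed with the parameter $q$. Then put $e_j=(-\varphi,1)$. For every other $j\in\mathbb N$ put $e_j=(1,0)$. Define
$$K=\Big\{\sum_{j\ge1}\varepsilon_j2^{-j}e_j:\varepsilon_j\in\{0,1\}\Big\},$$
and let $\mu$ be the law of this sum when the $\varepsilon_j$ are independent fair bits.

**$K$ is Ahlfors 1-regular.** The terms with $j>k$ contribute a vector of length less than $2^{1-k}$. This gives $\mu(B(z,2^{2-k}))\ge2^{-k}$ for $z\in K$.

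For the upper bound, it suffices to show that only $O(1)$ words $\varepsilon_1\dots\varepsilon_k$ have their partial sum in a given ball of radius $O(2^{-k})$. The second coordinate of the partial sum lies in $2^{-k}\mathbb Z$, so it has $O(1)$ possible values. It determines the digits with $e_j\ne(1,0)$. Once those are fixed, the first coordinate leaves $O(1)$ choices for the remaining digits in the same way.

### The projections

We claim that
$$\dim\pi_\theta K\le1-(\alpha/\lambda)^2\qquad\text{for all }\theta\in D_q.\tag{2}$$

Write $\theta=\sum_{p\in S}\theta_p2^{-p}$ and take $i$ large. Put
$$\varphi=\sum_{p\le M_{i-1}}\theta_p2^{-p},\qquad \vartheta_h=\sum_{M_{h-1}<p\le M_h}\theta_p2^{-p},\qquad T=T_i\cap T_{i+1}.$$
Let $(n_0,n]$ be the block of generation $i$ labelled $(q,\varphi)$. Then $n\le M_{i+1}$. As $i\to\infty$ we have $n_0=o(n)$ and $L_{i+1}=O(M_i)=o(n)$.

Since $\pi_\theta(-\varphi,1)=\theta-\varphi=\vartheta_i+\vartheta_{i+1}+O(2^{-n})$, every point of $\pi_\theta K$ has the form
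$$v+x+\vartheta_iy+\vartheta_{i+1}y+O(2^{-n}).\tag{3}$$
Here $v$ takes at most $2^{n_0}$ values, $x\in\Sigma(\mathbb N\setminus T)$, and $y\in\Sigma(T\cap(n_0,n])$.

Let $h\in\{i,i+1\}$. If $j\in T_h$ and $p\in R_h$, then $j+p$ has residue in $[a_h+c_h+1,L_h]$ modulo $L_h$. So for each integer $k\ge0$ and each $p\in R_h$, the fractional part of $2^{kL_h}2^{-p}y$ is less than $2^{-a_h-c_h}$. The number $\vartheta_hy$ is a sum of at most $M_h=2^{c_h}$ terms $2^{-p}y$. Hence the fractional part of $2^{kL_h}\vartheta_hy$ is less than $2^{-a_h}$. This says that the binary digits of $\vartheta_hy$ vanish on $T_h$. In particular $\vartheta_hy\in\Sigma(\mathbb N\setminus T)$.

Since $L_i=o(a_{i+1})$ and $L_{i+1}=o(n)$, we have $|T\cap[1,n]|=((\alpha/\lambda)^2+o(1))n$. The complement of $T$ in $[1,n]$ consists of $O(n/L_i)=o(n)$ intervals. By (3) and Lemma 1, $\pi_\theta K$ is covered by $2^{(1-(\alpha/\lambda)^2+o(1))n}$ intervals of length $2^{-n}$. This proves (2).

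Letting $\alpha\to0$ and $\lambda\to\infty$ in (1) and (2) gives $\dim E(K,1)=1$. Taking $\lambda=2\alpha+2$ with $\alpha$ large gives $\dim E(K,u)>0$ for each $u>3/4$.

### Other values of $s$

Choose $N\subset\mathbb N$ with $|N\cap[1,k]|=|s-1|k+O(1)$.

If $3/4<s<1$, require $\varepsilon_j=0$ for $j\in N$. The counting argument above shows that the resulting subset of $K$ is $s$-regular. It still satisfies (2).

If $1<s<5/4$, add terms $\varepsilon_j'2^{-j}e_j'$ for $j\in N$, with new digits $\varepsilon'_j\in\{0,1\}$. Here $e_j'=(0,1)$ if $e_j=(1,0)$, and $e_j'=(1,0)$ otherwise. The same counting argument gives $s$-regularity. Covering numbers at scale $2^{-n}$ grow by a factor $O(2^{(s-1)n})$, so the bound in (2) becomes $s-(\alpha/\lambda)^2$.

In both cases the bound is below $\min\{s,1\}$ when $\alpha/\lambda$ is close to $1/2$. ∎

## 3. Entropy tools

For a real or vector random variable $V$, write $[V]_j=\lfloor2^jV\rfloor$, coordinatewise. We write $H$ for Shannon entropy and $I$ for mutual information. Besides the chain rule and data processing, we use the following standard facts.

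* If two variables determine each other up to $O(1)$ possibilities, exchanging them changes any conditional entropy by $O(1)$.
* If the law of $(V,V')$ has density at most $M$ with respect to a product of probability measures, then $I(V;V')\le\log M$.
* (Pinsker.) The law of $(V,V')$ is within total variation distance $\sqrt{I(V;V')}$ of the product of its marginals.
* (Fano.) Two laws on a set of size $M$ at total variation distance $\delta$ have entropies differing by at most $1+\delta\log M$.
* (Kaimanovich–Vershik [KV]; see also [H].) If $A,B_1,\dots,B_N$ are independent, real and finitely valued, and the $B_r$ have the same law, then
$$H(A+B_1+\dots+B_N)\le H(A)+N\big(H(A+B_1)-H(A)\big).$$
* (Erdős–Littlewood–Offord [E].) If $g_1,\dots,g_m>\delta$ and the $\varepsilon_r$ are independent fair bits, then $\sum\varepsilon_rg_r$ lies in any given interval of length $\delta$ with probability at most $m^{-1/2}$.

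**Lemma 2.** Let $V,V'$ be real and conditionally i.i.d. given $Z$, and let $[V]_j$ be a function of $Z$. Then for $b\in\mathbb N$,
$$H([V]_{j+b}\mid Z)\le3+b\,\mathbb P(|V-V'|>2^{-j-b}).$$

*Proof.* Conditioning also on $V'$ does not change the left side. Revealing whether $|V-V'|>2^{-j-b}$ costs at most one bit. If it holds, $[V]_{j+b}$ has at most $2^b$ possible values. Otherwise it has at most 3. ∎

The next lemma is a form of Hochman's inverse theorem [H]. We need explicit dependence on the window length, so we give a proof. It uses a decomposition into two-point measures, as in [V].

**Lemma 3.** Let $\ell$ be sufficiently large and $w\ge2^{6\ell}$. Put $h_i(V)=H([V]_{i+\ell}\mid[V]_i)\in[0,\ell]$. Let $A,B$ be independent with values in $2^{-w}\mathbb Z\cap[-3,3]$, and let $\Delta=H(A+B)-H(A)$. Then, with an absolute implied constant,
$$\frac1w\sum_{i=0}^{w-1}\min\{\ell-h_i(A),\,h_{i+\ell}(B)\}=O(1+\Delta).$$

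*Proof.* Let $W$ be a sum of $N=2^{5\ell}$ independent copies of $B$, independent of $A$. We first show that
$$h_{i+\ell}(B)\ge4\quad\Longrightarrow\quad h_i(W)\ge\ell-O(1).\tag{4}$$

Let $B'$ be a conditionally independent copy of $B$ given $[B]_{i+\ell}$. By Lemma 2, we have $2^{-i-2\ell}<|B-B'|<2^{-i-\ell}$ with probability at least $1/\ell$. So for some integer $a\in(i+\ell,i+2\ell]$, the event $2^{-a}<|B-B'|\le2^{1-a}$ has probability at least $\ell^{-2}$. Call such pairs *good*, and put $m=4^{a-i}\le2^{4\ell}$.

Generate $W$ by sampling $N$ independent copies of $(B,B')$ and choosing one member of each pair by a fair coin. By Chebyshev's inequality, there are at least $m$ good pairs with probability at least $1-1/\ell$. On that event, condition on all the pairs, and on all the coins except those of the first $m$ good pairs. Then
$$W=\text{const}+\sum_{r=1}^m\varepsilon_rg_r,\qquad 2^{-a}<g_r\le2^{1-a}.$$
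Its variance is at most $m4^{-a}=4^{-i}$, so $[W]_i$ has entropy $O(1)$. By Erdős–Littlewood–Offord, each value of $[W]_{i+\ell}$ has probability at most $2^{a-i-\ell}m^{-1/2}=2^{-\ell}$. So the conditioned variable has $h_i\ge\ell-O(1)$. Further conditioning can only decrease conditional entropy on average, and (4) follows.

Conditioning on either summand gives $h_i(A+W)\ge\max\{h_i(A),h_i(W)\}-O(1)$. Together with (4), this shows that for every $i$,
$$h_i(A+W)-h_i(A)\ge\min\{\ell-h_i(A),\,h_{i+\ell}(B)\}-O(1).\tag{5}$$

For $V$ with values in $2^{-w}\mathbb Z$, telescoping gives $\sum_{i<w}h_i(V)=\ell H(V)-\sum_{r<\ell}H([V]_r)$. By Kaimanovich–Vershik, the left sides of (5) therefore sum to at most $\ell N\Delta+O(\ell^2)$. Since $\ell N\le w$, the lemma follows. ∎

## 4. From short windows to long ones

Fix $0<s<2$, $\tau>0$ and $C_0\ge1$. A *level-$k$* interval or square is a half-open dyadic one of side $2^{-k}$. Fix a probability measure $\nu$ on $[0,1)$ that gives each level-$k$ interval mass at most $C_02^{-\tau k}$.

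A *regular pair* is a Borel set $K\subset[0,1)^2$ together with a measure $\mu$ concentrated on $K$ such that, for all $k,j\ge0$ and all level-$k$ squares $Q$,
$$\mu(Q)\le C_02^{-sk},\qquad K\cap Q\text{ meets at most }C_02^{sj}\text{ squares of level }k+j.\tag{6}$$

Let $Q_k(z)$ be the level-$k$ square containing $z$. Call $(z,\theta)\in K\times[0,1)$ *$(\gamma,k,\ell)$-heavy* if the set
$$\{z'\in K\cap Q_k(z):|\pi_\theta z'-\pi_\theta z|<10\cdot2^{-k-\ell}\}$$
meets more than $2^{(s-\gamma)\ell}$ squares of level $k+\ell$. This condition is relatively open over each level-$k$ square, so it defines a Borel set.

Let $\epsilon(\gamma,\ell)$ be the supremum, over all regular pairs, of the $\mu\times\nu$ measure of the $(\gamma,0,\ell)$-heavy set. Blowing up a level-$k$ square and multiplying the measure by $2^{sk}$ preserves (6). So one bound serves every window:
$$(\mu\times\nu)\{(\gamma,k,\ell)\text{-heavy}\}\le C_0\,\epsilon(\gamma,\ell)\qquad\text{for all }k\ge0.\tag{7}$$

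For $\gamma<\min\{s,1\}$, define $F(\gamma)$ by
$$\frac{s-F(\gamma)}{s-\gamma}+\frac{1-F(\gamma)}{1-\gamma}=1.\tag{8}$$
Then $F$ is continuous and $\gamma<F(\gamma)<\min\{s,1\}$.

**Proposition 4.** Let $\gamma<\min\{s,1\}$ and $u<F(\gamma)$. Suppose that integers $\ell=\ell(n)$ and reals $\Lambda=\Lambda(n)$ satisfy
$$\ell\to\infty,\qquad \ell\le\tfrac1{100}\log n,\qquad0\le\Lambda\le n^{1/10},\qquad2^\Lambda\epsilon(\gamma,\ell)\to0.$$
Then $\epsilon(u,n)\le2^{-\Lambda}$ for all large $n$.

*Proof.* Suppose that for arbitrarily large $n$ there is a regular pair whose $(u,0,n)$-heavy set $G$ has measure greater than $2^{-\Lambda}$. Implied constants may depend on $s,\tau,C_0,\gamma,u$. Put
$$w=\lfloor n^{1/10}\rfloor,\qquad P=\lfloor n^{1/2}\rfloor,\qquad b=\lceil5/\tau\rceil.$$
We write $\operatorname{avg}_k$ for the average over $0\le k<n$.

Let $(X,\Theta)$ have law $\mu\times\nu$ restricted to $G$ and normalised. Write $X=(x,y)$, $X_j=[X]_j$ and $y_j=[y]_j$. The density of $(X,\Theta)$ is at most $2^\Lambda$, and $\Lambda=O(w)$. Hence
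$$I(X;\Theta)=O(w),\qquad H(X_n)\ge sn-O(w),\qquad H([\Theta]_P\mid X)\ge\tau P-O(w).\tag{9}$$

For $\theta\in[0,1)$ put $U^\theta_j=\lfloor\pi_\theta X_j\rfloor$. This is a function of $X_j$ and $\theta$, and $0\le2^j\pi_\theta X-U_j^\theta<3$. So $U^\theta_{j+r}$ determines $U^\theta_j$ up to $O(1)$ possibilities, and $U^\theta_j$ determines $U^\theta_{j+r}$ up to $O(2^r)$ possibilities.

For each $\theta$, the set $\{\pi_\theta z:(z,\theta)\in G\}$ is covered by $O(2^{un})$ intervals of length $2^{-n}$. Indeed, each point of a $2^{-n}$-separated subset accounts for more than $2^{(s-u)n}$ of the $O(2^{sn})$ level-$n$ squares meeting $K$, and each square is counted $O(1)$ times.

**Step 1: coupling two directions.** Choose $p$ uniformly from $\{w,\dots,P\}$, independently of $(X,\Theta)$. Given $p$, let $\Theta'$ be a conditionally independent copy of $\Theta$ given $(X,[\Theta]_p)$. The joint law is symmetric in $\Theta$ and $\Theta'$, and $[\Theta']_p=[\Theta]_p$. For fixed $p$, conditional independence gives
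$$I(X;\Theta'\mid\Theta)\le I(X,\Theta;\Theta'\mid[\Theta]_p)=I(X;\Theta'\mid[\Theta']_p)\le I(X;\Theta')=O(w).\tag{10}$$

By (9) and telescoping, the average over $p$ of $H([\Theta]_{p+b}\mid X,[\Theta]_p)$ is at least $b\tau-o(1)\ge4$. So Lemma 2 gives
$$\mathbb P\big(2^{-p-b}<|\Theta-\Theta'|<2^{-p}\big)\ge1/b.\tag{11}$$

Next let $g(k,j)=H(U^\Theta_{j+w}\mid U^\Theta_j,X_k,\Theta)$. It is non-increasing in $k$ and lies in $[0,w+O(1)]$. Also
$$I(U^\Theta_{k+p+w};X_{k+w}\mid X_k,U^\Theta_{k+p},\Theta)=g(k,k+p)-g(k+w,k+p).\tag{12}$$
For each $j$ we have $\sum_{k\ge0}(g(k,j)-g(k+w,j))=O(w^2)$. Only $O(n)$ values $j=k+p$ occur. So the average of (12) over $k$ and $p$ is $O(w^2/P)$.

All the variables in (12) are functions of $(X_{k+p+w},\Theta)$. By the chain rule, conditioning also on $\Theta'$ increases (12) by at most $I(X_{k+p+w};\Theta'\mid X_k,\Theta)$. For fixed $p$, these terms sum over $k$ to at most $(p+w)I(X;\Theta'\mid\Theta)=O(Pw)$. So with $\Theta'$ added to the conditioning, the average of (12) is
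$$O(w^2/P+Pw/n)=O(w^{-3}).\tag{13}$$

**Step 2: fixing the two directions.** We claim that there is a value $(p,\theta,\theta')$ of $(p,\Theta,\Theta')$ such that $\xi:=2^p(\theta'-\theta)$ satisfies $2^{-b}<|\xi|<1$, and the conditional law of $X$ has the following properties for both $\omega=\theta$ and $\omega=\theta'$:

* **(a)** $H(X_n)\ge sn-O(w)$ and $H(U_n^\omega)\le un+O(1)$;
* **(b)** $\sum_{k<2n}\mathbb P\big((X,\omega)\text{ is }(\gamma,k,\ell)\text{-heavy}\big)=o(n)$;
* **(c)** $\operatorname{avg}_kI(U^\omega_{k+p+w};X_{k+w}\mid X_k,U^\omega_{k+p})=O(w^{-3})$.

The second bound in (a) holds almost surely, because $(X,\Theta)$ and $(X,\Theta')$ lie in $G$. For the rest, consider three non-negative functions of $(p,\Theta,\Theta')$:

* $sn+\log C_0-H(X_n)$, which has mean $O(w)$ by (9) and (10);
* the left side of (b), summed over both directions, which has mean $O(n2^\Lambda\epsilon(\gamma,\ell))=o(n)$ by (7);
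* the left side of (c), summed over both directions, which has mean $O(w^{-3})$ by (13) and symmetry.

Each exceeds $4b$ times its mean with probability at most $1/(4b)$. Comparing with (11) proves the claim.

From now on $p,\theta,\theta'$ are fixed, and $X$ has this conditional law. Write $U_j=U_j^\theta$ and $U_j'=U_j^{\theta'}$. Exchanging $\theta$ and $\theta'$ if necessary, we may assume that
$$\operatorname{avg}_kH(U'_{k+p+w}\mid X_k)\le\operatorname{avg}_kH(U_{k+p+w}\mid X_k).\tag{14}$$

**Step 3: a sum with little entropy growth.** Put $Z_k=(X_k,U_{k+p})$. We have
$$2^{k+p}\pi_{\theta'}X=2^{k+p}\pi_\theta X+\xi\,2^ky.\tag{15}$$
So, given $X_k$, each of $U_{k+p+w}$ and $U'_{k+p+w}$ determines $U_{k+p}$ up to $O(1)$ possibilities. If $V$ is either of these two variables, then
$$H(V\mid Z_k)=H(V\mid X_k)-H(U_{k+p}\mid X_k)+O(1).$$
Thus (14) remains true, up to $O(1)$, with $Z_k$ in place of $X_k$.

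For each $k$ define
$$A=2^{-w}U_{k+p+w}-U_{k+p},\qquad B=2^{-w}\lfloor\xi(y_{k+w}-2^wy_k)\rfloor.$$
Both lie in $2^{-w}\mathbb Z\cap[-3,3]$. By (15),
$$2^w(A+B)=U'_{k+p+w}-2^w(U_{k+p}+\xi y_k)+O(1).$$
Therefore
$$\operatorname{avg}_k\big(H(A+B\mid Z_k)-H(A\mid Z_k)\big)\le O(1).\tag{16}$$

Let $\mathbf E$ denote the average over $k$, over the value $z$ of $Z_k$ weighted by its probability, and over $0\le i\le w-2\ell$. A subscript $z$ means conditioning on $Z_k=z$.

Given $Z_k$, the variable $A$ is a function of $U_{k+p+w}$, and $B$ is a function of $X_{k+w}$. By (c) and Pinsker, the conditional law of $(A,B)$ is at average total variation distance $O(w^{-3/2})$ from the product of its marginals. The sum takes $O(2^w)$ values. So by Fano, (16) remains true if $A$ and $B$ are made conditionally independent with the same marginals. Since $w\ge2^{6\ell}$, Lemma 3 now gives
$$\mathbf E\min\{d,f\}=O(1),\tag{17}$$
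where
$$d=\ell-H_z([A]_{i+\ell}\mid[A]_i),\qquad f=H_z([B]_{i+2\ell}\mid[B]_{i+\ell}).$$

We rewrite $d$ and $f$ in terms of $U$ and $X$. Fix $Z_k=z$ and $0\le r\le w$. Then $[A]_r$ and $U_{k+p+r}$ determine each other up to $O(1)$ possibilities. So do $[B]_r$ and $y_{k+r}$, because $|\xi|>2^{-b}$. So do $y_{k+r}$ and $X_{k+r}$, because $x=\pi_\theta X-\theta y$, the value $U_{k+p}$ is known, and $p\ge r$. Hence, with $j=k+p+i$ and $m=k+i+\ell$,
$$d=\ell-H_z(U_{j+\ell}\mid U_j)+O(1),\qquad f=H_z(X_{m+\ell}\mid X_m)+O(1).\tag{18}$$
Thus $d$ is the entropy missing from the projection in one window, and $f$ is the entropy of a fibre in another.

**Step 4: lower bounds for $d$ and $f$.** By (a), $H(U_r)\le un+O(P)$ for all $r\le n+2P$. For fixed $i$, each of $j$ and $m$ runs through $n$ consecutive integers, starting at most at $2P$. Note also that $\ell P/n\to0$.

Dropping the conditioning on $Z_k$ in (18) and telescoping in $k$ gives
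$$\mathbf Ed\ge\ell-\mathbf E\big(H(U_{j+\ell})-H(U_j)\big)-O(1)\ge(1-u)\ell-O(1).\tag{19}$$

Put $U_*=U_{n+P}$. It determines each $U_{k+p}$ up to $O(1)$ possibilities, and $H(X_n\mid U_*)\ge(s-u)n-O(P)$ by (a). Telescoping again,
$$\mathbf Ef\ge\mathbf E\,H(X_{m+\ell}\mid X_m,U_*)-O(1)\ge(s-u)\ell-O(1).\tag{20}$$

**Step 5: upper bounds for $d$ and $f$.** Let $\mathcal B_r$ be the event that $(X,\theta)$ is $(\gamma,r,\ell)$-heavy. For $r'\ge r+\ell$ we have
$$H_z(X_{r+\ell}\mid X_r,U_{r'})\le(s-\gamma)\ell+2\ell\,\mathbb P_z(\mathcal B_r).\tag{21}$$
Indeed, the points of $K$ with given values of $X_r$ and $U_{r'}$ lie in one level-$r$ square, and their projections differ by less than $3\cdot2^{-r-\ell}$. If one of them is not heavy, they meet at most $2^{(s-\gamma)\ell}$ squares of level $r+\ell$. Otherwise they are all heavy, and we use the trivial bound of $4^\ell$ squares.

Apply (21) with $r=m$ and $r'=k+p$. Since $z$ fixes $U_{k+p}$, we get
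$$f\le(s-\gamma)\ell+2\ell\,\mathbb P_z(\mathcal B_m)+O(1).\tag{22}$$

Next,
$$H_z(U_{j+\ell}\mid U_j)\ge H_z(U_{j+\ell}\mid X_j)=H_z(X_{j+\ell}\mid X_j)-H_z(X_{j+\ell}\mid X_j,U_{j+\ell}).$$
Put $e=s\ell+\log C_0-H_z(X_{j+\ell}\mid X_j)$, which is non-negative by (6). Applying (21) with $r=j$ and $r'=j+\ell$ gives
$$d\le(1-\gamma)\ell+e+2\ell\,\mathbb P_z(\mathcal B_j)+O(1).\tag{23}$$

The variable $Z_k$ is a function of $X_j$. So averaging $H_z(X_{j+\ell}\mid X_j)$ over $z$ gives $H(X_{j+\ell}\mid X_j)$, and (a) with telescoping gives $\mathbf Ee=O(1)$. By (b), the probabilities in (22) and (23) have average $o(1)$.

**Step 6: conclusion.** Put $\bar d=d/((1-\gamma)\ell)$ and $\bar f=f/((s-\gamma)\ell)$. The error terms in (22) and (23) are non-negative and have average $o(\ell)$. Hence $\mathbf E\max\{\bar d,\bar f\}\le1+o(1)$. By (17), $\mathbf E\min\{\bar d,\bar f\}=o(1)$. Adding these and using (19) and (20), we obtain
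$$\frac{1-u}{1-\gamma}+\frac{s-u}{s-\gamma}\le1+o(1).$$
By (8), this contradicts $u<F(\gamma)$. ∎

## 5. Proof of Theorem B

Let $\gamma_0=\max\{0,s-1\}$. By (8), if $(s-\gamma,1-\gamma)=(a,a')$, then
$$(s-F(\gamma),\,1-F(\gamma))=\frac{(a^2,\,a'^2)}{a+a'}.$$
At $\gamma_0$ the two entries are $t$ and $1$, in some order. After two applications of $F$ they are $t^4$ and $1$, each divided by $(1+t)(1+t^2)$. Thus $F(F(\gamma_0))=u_s$.

**A summable estimate.** Work in the setting of Section 4, and let $u<u_s$. By continuity, choose $\gamma_1<F(\gamma_0)$ with $u<F(\gamma_1)$. Then choose $\gamma<\gamma_0$ with $\gamma_1<F(\gamma)$. Let $\ell=\lfloor\frac1{100}\log n\rfloor$.

Within a strip of width $O(2^{-\ell})$, the set $K$ meets $O(2^{\min\{s,1\}\ell})$ level-$\ell$ squares. Since $s-\gamma>\min\{s,1\}$, we have $\epsilon(\gamma,\ell)=0$ for large $\ell$. Proposition 4 with $\Lambda=n^{1/10}$ gives
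$$\epsilon(\gamma_1,n)\le2^{-n^{1/10}}\qquad\text{for all large }n.$$
This bound, used at length $\ell$, lets us apply Proposition 4 again, with $\gamma_1$ in place of $\gamma$ and $\Lambda=\frac12\ell^{1/10}$. We obtain
$$\epsilon(u,n)\le2^{-(\log n)^{1/11}}\qquad\text{for all large }n.\tag{24}$$

**Hausdorff dimension.** Let $K$ be Ahlfors $s$-regular. Shears preserve regularity, so it suffices to consider $\theta\in[0,1)$. Replace $K$ by its intersection with a small closed ball centred on $K$, and translate it into $[0,1)^2$. With the restricted measure $\mu\neq0$, this is a regular pair for some $C_0$.

It suffices to show that $E=E(K,v)\cap[0,1)$ has dimension zero for each $0<v<u_s$. This set is Borel, because the Hausdorff contents of the compact sets $\pi_\theta K$ are upper semicontinuous in $\theta$. Suppose $\dim E>0$. By Frostman's lemma, $E$ carries a measure $\nu$ as in Section 4, after enlarging $C_0$.

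Choose $u\in(v,u_s)$ and $1<\kappa<u/v$, and put $n_r=\lfloor\kappa^r\rfloor$. By (24), $\sum_r\epsilon(u,n_r)<\infty$. By Borel–Cantelli and Fubini, there is $\theta\in E$ such that, for $\mu$-almost every $z$, the pair $(z,\theta)$ is $(u,0,n_r)$-heavy for only finitely many $r$. For such $z$ and all large $r$, (6) gives
$$(\pi_\theta\mu)\big(B(\pi_\theta z,2^{-n_r})\big)\le C_02^{-un_r}.$$
So $\pi_\theta\mu$ has lower local dimension at least $u/\kappa$ almost everywhere. Hence $\dim\pi_\theta K\ge u/\kappa>v$, which contradicts $\theta\in E$. ∎

## 6. Proof of Theorem C

Here the projections must be small at every scale, so we let consecutive periodic patterns overlap. Fix a large integer $q$. In this section put $L_i=q^42^{i^2}$ and $M_i=iL_{i+1}$. For $0<\beta<1$ let
$$R_i=\{p\in\mathbb N:p\bmod L_i\le\beta L_i\},\qquad S(\beta)=\{p\in\mathbb N:p\in R_i\text{ for every }i\text{ with }p\le M_i\}.$$

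We first check that $S(\beta)$ has lower density at least $\beta^3$. For large $i$, it coincides with $R_i\cap R_{i+1}$ on $(M_{i-1},M_i]$. So $|S(\beta)\cap[1,M_i]|=(\beta^2+o(1))M_i$. For $M_{i-1}<r\le M_i$ we have $L_i=o(r)$, and therefore
$$|S(\beta)\cap[1,r]|\ge\beta^2M_{i-1}+\beta|R_{i+1}\cap(M_{i-1},r]|-o(r)\ge\beta^2|R_{i+1}\cap[1,r]|-o(r)\ge\beta^3r-o(r).$$

Let $T$ be the union, over all $i\ge1$, of the integer intervals
$$(h,\,h+q^{-4}L_i]\subset(M_{i-1},M_i]\qquad\text{with } h\equiv(1-1/q)L_i\pmod{L_i}.$$
Since $L_i=o(M_{i-1})$, the set $T$ has density $q^{-4}$. Also $T\cap[1,n]$ consists of $o(n)$ intervals. Put
$$K=\Sigma(\mathbb N\setminus T)\times\Sigma(S(1/q)),\qquad D=\Sigma(S(1-2/q)).$$
Then $\dim K\ge1-q^{-4}+q^{-3}>1$, and $\dim D\ge(1-2/q)^3>1-\eta$ for large $q$.

Let $\theta\in D$ and $y\in\Sigma(S(1/q))$, and expand $\theta y=\sum_{p,j}\theta_py_j2^{-p-j}$ in terms of their digits. Take one of the intervals $(h,h+q^{-4}L_i]$ and put $h'=h+L_i/q$. Then $h'\le M_i$, because $L_i$ divides $M_i$.

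A non-zero term with $p+j\le M_i$ has $(p+j)\bmod L_i\le(1-1/q)L_i$. So no non-zero term has $h<p+j\le h'$. Hence $\theta y$ is a multiple of $2^{-h}$ plus a non-negative remainder of size at most
$$\sum_{m>h'}m2^{-m}\le(M_i+2)2^{-h'}<2^{-h-q^{-4}L_i},$$
provided $i$ is large. Thus the binary digits of $\theta y$ vanish on $T$, apart from a fixed finite set of positions. Lemma 1, applied for every $n$, gives $\overline{\dim}_{\rm B}\,\pi_\theta K\le1-q^{-4}$ for all $\theta\in D$. ∎
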